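\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\title{Future stability of expanding vacuum space-times on the three-torus, without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\bg}{\bar\gamma}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We study vacuum perturbations of Minkowski space-time which are periodic in the three space directions. If the gravitational waves in the perturbation are not invariant under a line of translations, and if their amplitude is small enough, we prove that the solution is causally geodesically complete in the direction in which it expands. This gives an open set of future complete solutions of the vacuum Einstein equations on $\T^3$, with no symmetry and no cosmological constant. The waves cannot disperse, and their energy drives the expansion for all time: the metric converges to the Friedmann metric of a universe filled with radiation. The quadratic terms then decay like $\frac1t$, with a constant which is not small. We control them by using the oscillations of the waves along light rays, and the almost conservation of the action of each Fourier mode.
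\end{abstract}

\section{Introduction}

This paper concerns the long time behaviour of solutions of the vacuum Einstein equations
\begin{equation}\label{eve}
\Ric(\mathbf g)=0
\end{equation}
whose Cauchy surfaces are tori $\T^3=(\R/2\pi\Z)^3$. The simplest one is the quotient of Minkowski space-time by a lattice of space-like translations. We ask what happens to its perturbations.

Asymptotically flat perturbations of Minkowski space-time disperse, by the theorems of Christodoulou and Klainerman \cite{ck} and of Lindblad and Rodnianski \cite{lr}. Huneau \cite{hun} proved stability for perturbations which are invariant under a line of translations and localized in the two other directions. There the waves decay so slowly that their energy has to be built into the background metric. With the same symmetry, Choquet-Bruhat and Moncrief \cite{cbm} had obtained future complete solutions on $\Sigma\times\mathbb S^1$, where $\Sigma$ is a closed surface of genus at least two. Without symmetry, Andersson and Moncrief \cite{am2} proved the future stability of the Milne solution on a closed hyperbolic manifold. In these two works, negative curvature produces a fast expansion which does not depend on the perturbation.

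On $\T^3$ there is no such curvature. Brill and Deser \cite{bd} observed that the constraints force a perturbed flat torus to expand or to contract. Inhomogeneous solutions with two Killing fields have been studied by Ringstr\"om \cite{ring1,ring2} and by LeFloch and Smulevici \cite{ls}. In that class the homogeneous solutions are unstable, and the waves affect the leading order of the geometry (see also Lott \cite{lott}). To our knowledge, no open set of future complete solutions of \eqref{eve} without symmetry was known on $\T^3$, or on any closed three-manifold which is not hyperbolic.

We construct such a set, and we determine the asymptotics of its elements. They converge to
\begin{equation}\label{flrw}
\mathbf g_\infty=c_\infty^2t^2\,(-dt^2+\gamma_\infty),
\end{equation}
where $\gamma_\infty$ is a flat metric. This is not a vacuum solution. It is the Friedmann solution for a fluid whose pressure is one third of its energy density. The idea that short gravitational waves act as radiation goes back to Isaacson \cite{isa}, and was developed by Burnett \cite{bur}, Green and Wald \cite{gw}, and Huneau and Luk \cite{hl}. These works consider families of solutions on a fixed region, with a wavelength tending to zero. Here the effective matter describes a single solution as $t\to\infty$, and it does so stably.

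\subsection{Einstein equations in constant mean curvature gauge}

Let $dx$ be the Lebesgue measure on $\T^3$, normalized to have mass one. A bar denotes the mean value, $\bar f=\int f\,dx$, taken componentwise for tensors. We write
\begin{equation}\label{metric}
\mathbf g=a(t)^2\left(-n^2dt^2+\gamma_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt)\right).
\end{equation}
As in \cite{am1}, we ask that the slices of constant $t$ have constant mean curvature, and that their coordinates are harmonic, $\Delta_\gamma x^i=0$. We fix $a$, the time parameter and the translations by
\begin{equation}\label{norma}
\int\sqrt{\det\gamma}\,dx=1,\qquad \int n\sqrt{\det\gamma}\,dx=1,\qquad \bar\beta=0 .
\end{equation}
A prime denotes a time derivative, and we set $H=a'/a$. The second fundamental form, counted positively for an expanding slice, is then $a(H\gamma+\frac12P)$ with $P$ trace-free. The constraint equations are
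\begin{equation}\label{contr}
R(\gamma)=\tfrac14|P|_\gamma^2-6H^2,\qquad \tr_\gamma P=0,\qquad \dv_\gamma P=0,
\end{equation}
and the evolution equations are
\begin{align}
(\partial_t-\mathcal L_\beta)\gamma&=nP+2H(n-1)\gamma,\label{eqg}\\
(\partial_t-\mathcal L_\beta)P&=-2n\Ric(\gamma)+2\nabla^2n+nP\gamma^{-1}P-H(1+n)P+2(H^2-H'-3nH^2)\gamma.\label{eqP}
\end{align}
For the endomorphism $\Sigma=\frac12\gamma^{-1}P$ they give
\begin{equation}\label{eqS}
(\partial_t-\mathcal L_\beta)\Sigma=H(1-3n)\Sigma+\left(\gamma^{-1}\nabla^2n-n\gamma^{-1}\Ric(\gamma)\right)^\circ,
\end{equation}
where ${}^\circ$ is the trace-free part. In harmonic coordinates $\Delta_\gamma=\gamma^{jl}\partial_j\partial_l$ on functions, and
\begin{equation}\label{ric}
\Ric(\gamma)=-\tfrac12\gamma^{jl}\partial_j\partial_l\gamma+Q(\gamma)(\partial\gamma,\partial\gamma),
\end{equation}
where the quadratic form $Q$ is covariant under linear changes of coordinates. Here and below $\partial$ denotes space derivatives. Differentiating $\tr_\gamma P=0$ and $\Delta_\gamma x^i=0$ in time, we obtain
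\begin{align}
\gamma^{jl}\partial_j\partial_ln&=\tfrac14n|P|^2_\gamma+3H^2(n-1)+3H',\label{lapse}\\
\gamma^{jl}\partial_j\partial_l\beta^i&=nP^{jl}\Gamma^i_{jl}-P^{ij}\partial_jn+H\gamma^{ij}\partial_jn,\label{shift}
\end{align}
with indices raised by $\gamma$. The integral of \eqref{lapse} is
\begin{equation}\label{eqH}
H'=-\tfrac1{12}\int n|P|^2_\gamma\sqrt{\det\gamma}\,dx .
\end{equation}

\subsection{The initial data}

We write $f=\sum_{k\in\Z^3}f_ke^{ik\cdot x}$, $\jp k=(1+|k|^2)^{1/2}$, and
$$\|f\|_m^2=\sum_k\jp k^{2m}|f_k|^2,\qquad \|f\|_{W^m}=\sum_k\jp k^m|f_k|\lesssim\|f\|_{m+2}.$$
We separate the homogeneous part of the unknowns from the waves,
$$\gamma=\bg+h,\qquad P=\bar P+p,$$
and we measure their size by
$$Y_m=|H|+\|\partial\gamma\|_m+\|P\|_m .$$

All data are smooth. We call \emph{normalized data} a solution $(\gamma,P,H)$ of \eqref{contr} in harmonic coordinates, of volume one, with $H$ equal to a constant $\ep>0$. We take $a(0)=1$. Our assumptions involve a constant $A_0\geq1$, which may be large:
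\begin{gather}
A_0^{-1}\leq\bg\leq A_0,\qquad Y_{10}\leq A_0\ep,\label{h1}\\
\sum_{k\neq0}(k\cdot X)^2\left(|h_k|^2+|k|^{-2}|p_k|^2\right)\geq A_0^{-1}\ep^2|X|^2\qquad\text{for all }X\in\R^3.\label{h2}
\end{gather}
Condition \eqref{h2} says that no translation $X\cdot\partial$ is close to being a symmetry of the data. Examples are constructed in Appendix \ref{app}.

\subsection{Some basic tools}

\paragraph{Waves and actions.} Set $\bar\Delta=\bg^{jl}\partial_j\partial_l$. For $k\neq0$, set $k^\sharp=\bg^{-1}k$ and $\omega_k=|k|_{\bg}$. Let $\Pi_k$ be the $\bg$-orthogonal projection onto the symmetric tensors $T$ with $\tr_{\bg}T=0$ and $T(k^\sharp,\cdot)=0$. It is smooth in $\bg$, uniformly in $k$. We define
$$z_k^\pm=\Pi_k(p_k\pm i\omega_kh_k),\qquad I_k=\frac{a^2|z^+_k|_{\bg}^2}{\omega_k}.$$
The tensor $z_k^-$ is the complex conjugate of $z^+_{-k}$. We call $I_k$ the action of the mode $k$.

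\paragraph{Products and commutators.} Let $\Lambda$ be the Fourier multiplier $\jp k$. For $s\geq2$ and $j\in\{0,1\}$ we have
\begin{gather}
\|fg\|_s\leq\|f\|_{W^0}\|g\|_s+\|g\|_{W^0}\|f\|_s+C_s\left(\|f\|_{W^1}\|g\|_{s-1}+\|g\|_{W^1}\|f\|_{s-1}\right),\label{prod}\\
\|[\Lambda^s,f]g\|_j\leq C_s\left(\|f\|_{W^1}\|g\|_{s+j-1}+\|f\|_{s+j}\|g\|_{W^0}\right),\label{com1}\\
\|[\Lambda^s,f]g+s\,\partial_lf\,\partial_l\Lambda^{s-2}g\|_0\leq C_s\left(\|f\|_{W^2}\|g\|_{s-2}+\|f\|_s\|g\|_{W^0}\right).\label{com2}
\end{gather}
They follow from Young's inequality and from Taylor's formula for $\jp{k+\kappa}^s$, by separating the cases $|\kappa|\leq|k|$ and $|\kappa|>|k|$. It will matter that the first two terms in \eqref{prod} carry no constant depending on $s$. We also use the usual Moser estimates for products and compositions.

\paragraph{Symbols.} To a function $b(x,\xi)=\sum_\kappa b_\kappa(\xi)e^{i\kappa\cdot x}$ on $\T^3\times\R^3$ we associate
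$$\Op(b)f=\sum_kb(x,k)f_ke^{ik\cdot x},\qquad [b]_m=\sum_\kappa\jp\kappa^4\sup_\xi\sum_{j\leq2}\jp\xi^{j-m}|\nabla^j_\xi b_\kappa(\xi)| .$$
We denote by $\widetilde b=b-b_0$ its non-constant part in $x$, and by $\dagger$ the adjoint in $L^2$.

\begin{lm}\label{calc}
Let $m,m'\in\{0,1\}$. With numerical constants, we have
\begin{enumerate}
\item $\|\Op(b)f\|_0\leq\left(\sum_\kappa\sup_k\jp k^{-m}|b_\kappa(k)|\right)\|f\|_m$;
\item $\|\Op(b)\Op(c)f-\Op(bc)f\|_0\lesssim[b]_m[\widetilde c\,]_{m'}\|f\|_{m+m'-1}$;
\item if $b$ is real, $\|\Op(b)^\dagger f-\Op(b)f\|_0\lesssim[\widetilde b\,]_m\|f\|_{m-1}$;
\item if $c=c(\xi)$, $\|i[\Op(b),\Op(c)]f+\Op(\nabla c\cdot\partial b)f\|_0\lesssim[b]_0[c]_1\|f\|_{-1}$.
\end{enumerate}
\end{lm}

\begin{proof}
We have $\Op(b)=\sum e^{i\kappa\cdot x}b_\kappa(D)$ with $D=-i\partial$, which gives 1. The other statements follow from $c(D)e^{i\kappa\cdot x}=e^{i\kappa\cdot x}c(D+\kappa)$. Indeed, for a multiplier $c$ of order $m$, Taylor's formula and Peetre's inequality give
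\begin{align*}
|c(k+\kappa)-c(k)|&\lesssim[c]_m\jp\kappa^2\jp k^{m-1},\\
|c(k+\kappa)-c(k)-\kappa\cdot\nabla c(k)|&\lesssim[c]_m\jp\kappa^4\jp k^{m-2}.\qedhere
\end{align*}
\end{proof}

\paragraph{Local theory.} Smooth solutions of the constraints have a unique maximal globally hyperbolic development \cite{cbg}. On a compact part of it, nearby data have nearby developments, which depend smoothly on parameters in a suitable gauge (see for instance \cite{book} for Cauchy stability). These are the only results on \eqref{eve} that we need, apart from Hawking's theorem in Corollary \ref{cor}.

\subsection{Main result}

\begin{thm}\label{main}
For every $A_0\geq1$ there is an integer $s$, and for every $B\geq1$ there are $\ep_0>0$ and $C$, with the following property. Consider normalized data with $\ep\leq\ep_0$ which satisfy \eqref{h1}, \eqref{h2} and $Y_s\leq B\ep$.

Then their maximal development is future causally geodesically complete. The future of the initial slice is $[0,\infty)\times\T^3$, with a metric of the form \eqref{metric}, and
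\begin{equation}\label{decay}
\|\gamma-\bg\|_{11}+\|P\|_{10}\leq\frac{C\ep}{1+\ep t},\qquad \|n-1\|_{12}+\|\beta\|_{12}\leq\frac{C\ep^2}{(1+\ep t)^2}.
\end{equation}
As $t\to\infty$ we have
$$\frac{a(t)}t\to c_\infty>0,\qquad \bg(t)\to\gamma_\infty,\qquad t\bar P(t)\to0,\qquad I_k(t)\to I_k^\infty .$$
The limits satisfy $\sum_k\jp k^{21}|I_k^\infty-I_k(0)|\leq C\ep^3$ and
\begin{equation}\label{equil}
\sum_{k\neq0}I_k^\infty\,\frac{k\otimes k}{|k|_{\gamma_\infty}}=8c_\infty^2\,\gamma_\infty .
\end{equation}
Among constant metrics $\gamma$ of determinant one, $\gamma_\infty$ is the unique minimizer of $\sum_kI_k^\infty|k|_\gamma$.
\end{thm}

The next statement involves no gauge condition on the data.

\begin{cor}\label{cor}
Let $\eta\mapsto(g_\eta,K_\eta)$ be a smooth curve of solutions of the vacuum constraints on $\T^3$, with $g_0$ constant and $K_0=0$. Let $(\dot g,\dot K)$ be its derivative at $\eta=0$, and compute $\Pi_k$ with the metric $g_0$. Assume that the frequencies $k\neq0$ for which $(\Pi_k\dot g_k,\Pi_k\dot K_k)\neq0$ span $\R^3$.

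Then for all small $\eta\neq0$, and for one of the two time orientations, the maximal development of $(g_\eta,K_\eta)$ is future causally geodesically complete and has the asymptotics of Theorem \ref{main}. It is past timelike incomplete. The same holds for all vacuum data in a $C^\infty$ neighbourhood of $(g_\eta,K_\eta)$. Such curves exist.
\end{cor}

\paragraph{Comments on Theorem \ref{main}}
\begin{itemize}
\item The theorem says that $(c_\infty t)^{-2}(\mathbf g-\mathbf g_\infty)\to0$, with $\mathbf g_\infty$ given by \eqref{flrw}. This is compatible with \eqref{eve} because the derivatives of the waves stay comparable to $H$. The trace of \eqref{equil} is the Friedmann equation. Its trace-free part says that the torus takes the shape in which the pressure of the waves is isotropic.
\item The data are small, but they are not small compared to the expansion rate, which is the relevant scale for large times. Since $A_0$ is arbitrary, we allow any wave profile without translation symmetry, and any ratio between the shear $\bar P$ and the waves.
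\item The spanning condition in Corollary \ref{cor} holds on an open and dense set of linearized solutions. It fails exactly when the waves are invariant under a line of translations. Some condition of this kind is necessary for the asymptotics, since $\bg$ leaves every compact set for the Kasner solutions.
\item The threshold $\ep_0$ depends on $A_0$, so we do not cover a full neighbourhood of the flat data. Nor do we address the conjecture, stated in \cite{ags} and recalled in \cite{hun}, that large asymptotically flat data with a translation symmetry have complete developments.
\end{itemize}

\subsection{Sketch of the proof}

If we keep only the main terms, the waves satisfy
$$h''+2Hh'-\bar\Delta h=h\,\partial^2h+(\partial h)^2+(h')^2 .$$
For the linear equation the actions $I_k$ are adiabatic invariants, so $h$ decays like $a^{-1}$. As in \cite{hun}, the non-oscillating quadratic terms cannot be treated as errors, and we put them in the background, which here is the pair $(a,\bg)$. The mean value of the Hamiltonian constraint is
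$$24a^2H^2\approx a^2|\bar P|^2+\sum_kI_k|k|_{\bg},$$
and the left-hand side is almost non-increasing. By \eqref{h2}, the last sum is a proper function of $\bg$. The shape of the torus is therefore confined to a compact set, $a'=aH$ is of size $\ep$, and $H$ is of size $\frac1t$. The averaged equations are those of a homogeneous gas of massless particles, whose isotropization is studied in \cite{lnt}.

The constraint also shows that the first derivatives of $h$ are not small compared to $\frac1t$. The standard energy estimate then lets $Y_s$ grow like $t^{Cs}$, with no smallness in $C$, and this is useless. We improve it in two steps.
\begin{itemize}
\item The part of the exponent which is proportional to $s$ comes from the change of frequency along light rays. A wave oscillates along every ray which is not parallel to it, and it does not act on parallel rays because it is transverse. We remove this contribution by a correction of the energy, and obtain a growth $t^C$ with $C$ independent of $s$. The correction is in the spirit of the modified energies of \cite{hitw} and of the escape functions of \cite{doi}. By interpolation, $Y_{50}/H$ grows very slowly if $s$ is large.
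\item We can now afford to lose derivatives, and we use a normal form \cite{sha} to prove that the actions are almost conserved. Three waves can be resonant only if their frequencies are collinear. In that case the interaction vanishes, because gravitational waves have helicity two.
\end{itemize}
The oscillation along rays also bounds the energy of causal geodesics, which gives their completeness.

\section{Bootstrap assumptions and proof of Theorem \ref{main}}

\subsection{Bootstrap assumptions}

We consider a smooth solution of \eqref{norma}--\eqref{eqH} on $[0,T)$, with data as in Theorem \ref{main}. For a constant $A>A_0$ to be chosen, we assume on $[0,T)$ that
\begin{equation}\label{boot}
A^{-1}\leq\bg\leq A,\qquad Y_{10}\leq AH,\qquad A^{-1}\ep\leq aH\leq2\ep .
\end{equation}
In particular $1+\ep t/A\leq a\leq1+2\ep t$ and $0<H\leq2\ep/a$. Time integrals will be computed with $H\,dt=d\log a$.

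We write $C_0$ for constants depending only on $A_0$, $C_A$ for constants depending only on $A$, and $C_m$ for constants depending on $A$ and on an index $m$. Constants $C$ may depend on $A$, $s$ and $B$. The parameters are chosen in the order $A_0$, $A$, $s$, $B$, $\ep$, and $\ep$ is always assumed small in terms of the others.

\subsection{Proof of Theorem \ref{main}}

\begin{prp}\label{prphigh}
There is $C_*\geq1$, depending only on $A$, such that for every integer $s\geq50$, if $Y_s(0)\leq B\ep$ then $Y_s\leq CHa^{C_*}$ on $[0,T)$.
\end{prp}

This is proved in Section \ref{sechigh}. We fix $s\geq400C_*$. Since $Y_{50}\lesssim Y_0^{1-50/s}Y_s^{50/s}$, we obtain
\begin{equation}\label{Y}
Y:=Y_{50}\leq CHa^{1/8}\leq C\ep a^{-7/8}.
\end{equation}

\begin{prp}\label{prpaction}
For $0\leq t_1\leq t_2<T$ we have
$$\sum_{k\neq0}\jp k^{21}|I_k(t_2)-I_k(t_1)|\leq C\ep^3a(t_1)^{-1/2}.$$
\end{prp}

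This is proved in Section \ref{secaction}. The next two propositions are proved in Section \ref{secback}.

\begin{prp}\label{prpimprove}
On $[0,T)$ we have $C_0^{-1}\leq\bg\leq C_0$, $Y_{10}\leq C_0H$ and $C_0^{-1}\ep\leq aH\leq\frac32\ep$.
\end{prp}

\begin{prp}\label{prplimit}
If $T=\infty$, the limits in Theorem \ref{main} exist and have the stated properties.
\end{prp}

The last one is proved in Section \ref{secgeo}.

\begin{prp}\label{prpgeo}
If $T=\infty$, the metric \eqref{metric} is future causally geodesically complete.
\end{prp}

\begin{proof}[Proof of Theorem \ref{main}]
We first note that the gauge exists near a compact slice of positive constant mean curvature with harmonic coordinates. The linearization of the mean curvature is $\Delta-|K|^2$, which is invertible. The implicit function theorem gives a family of constant mean curvature slices, and its lapse is positive by the maximum principle. Hodge theory gives harmonic coordinates on these slices, unique up to translations. We then impose \eqref{norma}.

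Choose $A$ larger than $2A_0$ and than twice the constant $C_0$ of Proposition \ref{prpimprove}. Let $T>0$ be the largest time such that the solution exists on $[0,T)$ and satisfies \eqref{boot}. Suppose that $T<\infty$. All the norms $Y_m$ are bounded on $[0,T)$, by the remark at the end of Section \ref{sechigh}. Hence the solution extends smoothly to $t=T$, where $H>0$. By local existence and the previous paragraph it extends beyond $T$. By Proposition \ref{prpimprove}, \eqref{boot} still holds for a short time. This is a contradiction, so $T=\infty$.

The estimates \eqref{decay} follow from \eqref{boot} and Lemma \ref{lmell} below. Propositions \ref{prplimit} and \ref{prpgeo} give the asymptotics and the completeness. Finally, each point in the future of the initial slice in the maximal development is joined to that slice by a timelike geodesic. By completeness it belongs to $[0,\infty)\times\T^3$.
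\end{proof}

\section{Structure of the equations}\label{secstr}

\subsection{The lapse and the shift}

For $10\leq m\leq s$ we denote by $\mathcal R_m$ any quantity of the form
$$\mathcal R_m=C_AHY_m+C_mHY_{m-1}+C_mH^2Y_m .$$
Its first constant does not depend on $m$. By \eqref{prod} and \eqref{boot}, a product of two components of $(H,\partial\gamma,P)$ is bounded in $\|\cdot\|_m$ by $\mathcal R_m$. By the Moser estimates, a product of three or more components of $(H,h,\partial\gamma,P)$ with a smooth function of $(\bg,h)$ is bounded by $C_mH^2Y_m$.

\begin{lm}\label{lmell}
For $10\leq m\leq s$ we have $\|n-1\|_{m+2}+\|\beta\|_{m+2}\leq\mathcal R_m$. In particular
$$\|n-1\|_{12}+\|\beta\|_{12}+|H'|\leq C_AH^2,\qquad\|\gamma'\|_{10}\leq C_AH .$$
\end{lm}

\begin{proof}
Let $Z_m=\|n-1\|_{m+2}+\|\beta\|_{m+2}$. By \eqref{norma}, $|\bar n-1|\leq\|n-\bar n\|_{L^\infty}$ and $\bar\beta=0$. Hence
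$$Z_m\leq C_A\left(\|\bar\Delta n\|_m+\|\bar\Delta\beta\|_m\right).$$
In \eqref{lapse} and \eqref{shift} we move $(\gamma^{jl}-\bg^{jl})\partial_j\partial_l$ to the right-hand side and we keep the non-zero frequencies, which removes $H'$. What remains consists of products of two components of $(\partial\gamma,P)$ with coefficients depending on $\bg$, and of terms bounded by $C_m(H^2Y_m+HZ_m+Z_{10}Y_m)$. For $m=10$ we absorb the last two terms and obtain $Z_{10}\leq C_AH^2$. For general $m$ we then absorb $C_mHZ_m$. The bounds for $H'$ and $\gamma'$ follow from \eqref{eqH} and \eqref{eqg}.
\end{proof}

\subsection{Consequences of the constraints}

In the rest of this section $m$ is $10$ or $50$, and $Y_m\leq1$. For $m=50$ this is ensured by \eqref{Y}, whose proof only uses the case $m=10$. We write $O_j$ for a function whose norm $\|\cdot\|_{m-4}$ is at most $C_mY_m^j$, or for its $k$-th Fourier coefficient. The remainders which come from expanding the equations are in fact bounded in $\|\cdot\|_{m-1}$, so they may be multiplied by $\omega_k$. By Lemma \ref{lmell}, $n-1$, $\beta$ and $H'$ are $O_2$.

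From now on traces, contractions and pointwise norms of tensors are taken with $\bg$, except in Section \ref{sechigh}, where we estimate components.

\begin{lm}\label{lmcontr}
We have $\det\bg=1+O_2$ and
\begin{gather}
p_k=\tfrac12(z_k^++z_k^-)+O_2,\qquad i\omega_kh_k=\tfrac12(z_k^+-z_k^-)+O_2,\label{tt}\\
\overline{\gamma^{-1}\Ric(\gamma)}=-\tfrac14\sum_k|h_k|^2\,k^\sharp\otimes k+O_3,\label{meanric}\\
24H^2=|\bar P|^2+\sum_{k\neq0}\left(|p_k|^2+\omega_k^2|h_k|^2\right)+O_3.\label{fried}
\end{gather}
\end{lm}

\begin{proof}
The first claim follows from \eqref{norma} and $\bar h=0$. By \eqref{ric}, $R(\gamma)=-\frac12\bar\Delta\tr h+O_2$, so \eqref{contr} gives $\tr h=O_2$. The harmonic condition is $\dv h=\frac12\partial\tr h+O_2$, so $\dv h=O_2$. The other two constraints give $\tr p=O_2$ and $\dv p=O_2$. Since
$$|T-\Pi_kT|\lesssim|\tr T|+\omega_k^{-1}|T(k^\sharp,\cdot)|$$
for symmetric $T$, we obtain \eqref{tt}.

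For \eqref{meanric} we use a $\bg$-orthonormal basis and the formula
$$R_{ij}=\partial_l\Gamma^l_{ij}-\partial_j\Gamma^l_{il}+\Gamma^l_{lr}\Gamma^r_{ij}-\Gamma^l_{jr}\Gamma^r_{il}.$$
The first two terms have mean zero. The third is $O_3$, because $\Gamma^l_{lr}=\frac12\partial_r\tr h+O_2=O_2$. In the last one we split
$$2\Gamma^l_{jr}=\partial_jh_{lr}+(\partial_rh_{lj}-\partial_lh_{rj})+O_2$$
into its symmetric and antisymmetric parts in $(l,r)$. Integrating by parts and using $\dv h=O_2$, we find
$$\overline{R_{ij}}=-\tfrac14\overline{\partial_ih_{lr}\partial_jh_{lr}}+\tfrac12\overline{\partial_rh_{li}\partial_rh_{lj}}+O_3 .$$
Raising an index with $\gamma^{-1}$ adds $-\overline{h_{il}R_{lj}}=\frac12\overline{h_{il}\bar\Delta h_{lj}}+O_3$, which cancels the second term. This proves \eqref{meanric}. Its trace, inserted in the mean value of the first equation in \eqref{contr}, gives \eqref{fried}.
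\end{proof}

This proof uses only the constraints and the choice of coordinates. It applies to any solution of \eqref{contr} in harmonic coordinates, of volume one, for which $Y_m$ is small.

\subsection{The equations for the Fourier modes}

Let $\mathcal ST=\frac12(\bar P\bg^{-1}T+T\bg^{-1}\bar P)$. Expanding \eqref{eqg} and \eqref{eqP}, we obtain
\begin{equation}\label{zero}
\bg'=\bar P+O_3,\qquad\bar P'=O_2,
\end{equation}
and, for $k\neq0$,
\begin{equation}\label{modes}
\begin{split}
h_k'&=p_k+(\mathcal L_\beta\bg)_k+O_3,\\
p_k'&=-\omega_k^2h_k-2Hp_k+2\mathcal Sp_k+\mathcal N_k+2(\partial^2n)_k+O_3,
\end{split}
\end{equation}
where
\begin{equation}\label{N}
\mathcal N=p\bg^{-1}p-h^{jl}\partial_j\partial_lh-2Q(\bg)(\partial h,\partial h).
\end{equation}
The tensors $(\mathcal L_\beta\bg)_k$ and $(\partial^2n)_k$ are of the form $k\otimes X+X\otimes k$, so they are annihilated by $\Pi_k$. We note two consequences of \eqref{modes}:
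\begin{gather}
(z_k^\pm)'=\pm i\omega_kz_k^\pm+O_2,\label{osc}\\
|p_k|^2-\omega_k^2|h_k|^2=\left(\re\jp{h_k,p_k}\right)'+O_3.\label{virial}
\end{gather}

\section{Oscillations along causal lines}\label{secosc}

In this section and the next one we use the results of Section \ref{secstr} with $m=10$, together with Lemma \ref{lmell}. It is convenient to write $\partial_0h$ for $p$. Given $0<\nu\leq1$, a vector $V\in\R^3$ and $l\in\{0,1,2,3\}$, we set $\Theta_l(t,x,V)=\sum_{\kappa\neq0}\Theta_{l,\kappa}e^{i\kappa\cdot x}$, with
$$\Theta_{l,\kappa}=\sum_\pm\frac{c^\pm_{l,\kappa}\,z^\pm_\kappa(V,V)}{\nu+i(\kappa\cdot V\pm\omega_\kappa)},\qquad c^\pm_{0,\kappa}=\frac12,\qquad c^\pm_{l,\kappa}=\pm\frac{\kappa_l}{2\omega_\kappa}\quad(l\geq1).$$
These functions are real. They are approximate primitives of $\partial_lh(V,V)$ along lines of velocity $V$.

\begin{lm}\label{lmtheta}
Uniformly in $\nu$, we have
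\begin{equation}\label{th1}
\sum_\kappa\sup_{|V|_{\bg}\leq1}|\Theta_{l,\kappa}|\leq C_AH .
\end{equation}
Moreover
\begin{equation}\label{th2}
(\partial_t+V\cdot\partial)\Theta_l=\partial_lh(V,V)-\nu\Theta_l+r_l,
\end{equation}
and, with a constant $C_\nu$ depending on $A$ and $\nu$,
\begin{equation}\label{th3}
\sum_\kappa\jp\kappa^4\sup_{|V|_{\bg}\leq2}\sum_{j\leq2}|\nabla_V^j\Theta_{l,\kappa}|\leq C_\nu H,\qquad\sum_\kappa\sup_{|V|_{\bg}\leq2}|r_{l,\kappa}|\leq C_\nu H^2 .
\end{equation}
\end{lm}

\begin{proof}
Let $V_\perp$ be the component of $V$ orthogonal to $\kappa^\sharp$. By transversality, $z^\pm_\kappa(V,V)=z^\pm_\kappa(V_\perp,V_\perp)$. If $|V|_{\bg}\leq1$, then
$$|V_\perp|^2\leq1-\frac{(\kappa\cdot V)^2}{\omega_\kappa^2}\leq2\left(1-\frac{|\kappa\cdot V|}{\omega_\kappa}\right)\leq\frac{2|\kappa\cdot V\pm\omega_\kappa|}{\omega_\kappa}.$$
Thus $|\Theta_{l,\kappa}|\leq C_A(|z_\kappa^+|+|z_\kappa^-|)$. By \eqref{boot}, $\sum\jp\kappa^6|z_\kappa^\pm|\leq C_AH$, and \eqref{th1} follows.

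The denominators have modulus at least $\nu$. Each derivative in $V$ or in $\bg$ therefore costs at most a factor $C_\nu\jp\kappa$, which gives the first bound in \eqref{th3}. By \eqref{osc}, the operator $\partial_t+V\cdot\partial$ multiplies each term of $\Theta_l$ by $i(\kappa\cdot V\pm\omega_\kappa)$, up to errors coming from the remainder in \eqref{osc} and from $\bg'$. By \eqref{tt}, $\sum_\pm c^\pm_{l,\kappa}z^\pm_\kappa=(\partial_lh)_\kappa+O_2$. This gives \eqref{th2} and the bound on $r_l$.
\end{proof}

\section{Higher order estimates}\label{sechigh}

We prove Proposition \ref{prphigh}. In this section $\jp{\cdot,\cdot}$ is the $L^2$ product, summed over the components of tensors, and $h^{ij}=\bg^{il}\bg^{jr}h_{lr}$.

\subsection{The commuted system}

With $D_t=\partial_t-\beta\cdot\partial$, equations \eqref{eqg}, \eqref{eqP} and \eqref{ric} read
$$D_t\gamma=nP+F_1,\qquad D_tP=n\gamma^{ij}\partial_i\partial_j\gamma+F_2 .$$
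The term $F_1$ is made of $\gamma\,\partial\beta$ and $H(n-1)\gamma$. The term $F_2$ is made of $\nabla^2n$, $P\,\partial\beta$, $H'\gamma$, and of products of two components of $(H,\partial\gamma,P)$ with coefficients depending on $(n,\gamma)$. We replace $(n,\gamma)$ by $(1,\bg)$ in all the coefficients, which produces errors bounded by $CH^2Y_s$. Lemma \ref{lmell} and the remarks preceding it then give
$$\|F_1\|_{s+1}+\|F_2\|_s\leq\mathcal R_s .$$

Let $v=\Lambda^sh$ and $q=\Lambda^sP$. By \eqref{com1} and Lemma \ref{lmell}, the commutators of $\Lambda^s$ with $n-1$, with $\beta$ and with $n\gamma^{ij}-\bg^{ij}+h^{ij}$ contribute at most $CH^2Y_s$. For the commutator with $-h^{ij}$ we use \eqref{com2}, whose right-hand side is at most $CHY_{s-1}$. We obtain
\begin{equation}\label{comsys}
D_tv=nq-\bg'+f_1,\qquad D_tq=n\gamma^{ij}\partial_i\partial_jv+f_*+f_2,
\end{equation}
where $\|f_1\|_1+\|f_2\|_0\leq\mathcal R_s$ and
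$$f_*=s\,\partial_lh^{ij}\,\partial_l\partial_i\partial_j\Lambda^{-2}v .$$
This is the only term of size $sHY_s$.

\subsection{Reduction to a half-wave equation}

Let $\chi(\xi)$ be a smooth radial function, equal to $0$ for $|\xi|\leq\frac14$ and to $1$ for $|\xi|\geq\frac12$. We set
$$\lambda=\chi|\xi|_{\gamma(x)},\qquad\lambda_0=\chi|\xi|_{\bg},\qquad\ell=n\lambda+\beta\cdot\xi .$$
By \eqref{boot} and Lemma \ref{lmell},
$$[\lambda_0]_1\leq C_A,\qquad[\lambda-\lambda_0]_1+[\ell-\lambda_0]_1+[\partial_t\lambda]_1\leq C_AH .$$
Here we bound the $\kappa$-th Fourier coefficient of a symbol by $\jp\kappa^{-8}$ times its norm $\|\cdot\|_8$ in $x$. We define
$$u=q+i\Op(\lambda)v,\qquad w=\Op(\lambda_0)v,\qquad u_0=q+iw .$$
The functions $q$ and $w$ are real, and $\|u-u_0\|_0\leq C_AHY_s$. Hence
\begin{equation}\label{equiv}
C_A^{-1}Y_s\leq H+\|u\|_0\leq C_AY_s,\qquad\|u\|_{-1}\leq C_A(Y_{s-1}+HY_s).
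\end{equation}
We have $n\gamma^{ij}\partial_i\partial_j=-\Op(n\lambda^2)$ and $\beta\cdot\partial=i\Op(\beta\cdot\xi)$, and $\Op(\lambda)$ annihilates the constant $\bg'$. So \eqref{comsys} and parts 1 and 2 of Lemma \ref{calc} give
\begin{equation}\label{half}
u'=i\Op(\ell)u+f_*+f,\qquad\|f\|_0\leq\mathcal R_s .
\end{equation}

Let $V(\xi)=\bg^{-1}\xi/|\xi|_{\bg}$, which equals $\nabla\lambda_0$ on $\Z^3\setminus\{0\}$. Then $f_*=-isMw$, where
$$M=\Op(\mu),\qquad\mu=\frac{\lambda_0\,\xi_l}{\jp\xi^2}\,\partial_lh(V,V).$$
The symbol $\mu$ is real and odd in $\xi$, so $M$ maps real functions to imaginary ones. In particular $f_*$ is real, and $\re\jp{Mq,q}=\re\jp{Mw,w}=0$. By part 3 of Lemma \ref{calc},
$$\re\jp{Mu_0,u_0}=\jp{iMw,q}+\jp{Mq,iw}=2\jp{iMw,q}+O(CHY_{s-1}Y_s).$$
Using \eqref{half}, and part 3 again for $\Op(\ell)$, we conclude that
\begin{equation}\label{en1}
\frac d{dt}\|u\|_0^2=-s\re\jp{Mu,u}+O(\mathcal R_sY_s).
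\end{equation}

\subsection{The corrected energy}

We take $\nu=\frac1s$ in Section \ref{secosc}, and we set
$$b(t,x,\xi)=\frac{\lambda_0\,\xi_l}{\jp\xi^2}\,\Theta_l(t,x,-V(\xi)).$$
By Lemma \ref{lmtheta} we have $[b]_0\leq CH$. By the same lemma and part 1 of Lemma \ref{calc}, the operator $\Op(\partial_tb-V\cdot\partial b)-M$ has norm at most $C_A\nu H+CH^2$ on $L^2$.

We differentiate $\jp{\Op(b)u,u}$ with \eqref{half}. The sources $f_*$ and $f$ contribute $O(CH^2Y_s^2)$. By parts 2 and 3 of Lemma \ref{calc}, so do $[\Op(b),\Op(\ell-\lambda_0)]$ and $\Op(\ell)^\dagger-\Op(\ell)$. By part 4, we may replace $i[\Op(b),\Op(\lambda_0)]$ by $-\Op(V\cdot\partial b)$, with an error $CH\|u\|_{-1}\|u\|_0$. Therefore
\begin{equation}\label{en2}
\frac d{dt}\re\jp{\Op(b)u,u}=\re\jp{Mu,u}+O\left(C_A\nu HY_s^2+CHY_{s-1}Y_s+CH^2Y_s^2\right).
\end{equation}
The corrected energy is
$$\mathcal E=H^2+\|u\|_0^2+s\re\jp{\Op(b)u,u}.$$
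For small $\ep$, \eqref{equiv} gives $C_A^{-1}Y_s^2\leq\mathcal E\leq C_AY_s^2$. The main terms in \eqref{en1} and \eqref{en2} cancel. Since $s\nu=1$ and $H'\leq0$, we get
$$\mathcal E'\leq C_AHY_s^2+CHY_{s-1}Y_s+CH^2Y_s^2 .$$
By interpolation, $CY_{s-1}\leq Y_s+C'H$ for another constant $C'$ of the same type. Hence, for small $\ep$,
$$\mathcal E'\leq C_AH\mathcal E+CH^3 .$$
Since $H\,dt=d\log a$ and $\int H^3dt\leq2\ep^2$, Gr\"onwall's lemma gives $\mathcal E\leq C\ep^2a^{C_A}$. As $\ep\leq AaH$, this proves Proposition \ref{prphigh}.

\medskip

Let us finally note that higher regularity is propagated without further smallness. For $m>s$, we commute $\Lambda^m$ with \eqref{lapse} and \eqref{shift}. With \eqref{com1} and interpolation, this gives $\|n-1\|_{m+2}+\|\beta\|_{m+2}\leq C_mY_m$. Then \eqref{equiv} and \eqref{half} hold at order $m$, with sources bounded by $C_mY_m$. So $Y_m$ grows at most exponentially.

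\section{Almost conservation of the actions}\label{secaction}

We prove Proposition \ref{prpaction}. From now on we take $m=50$ in Section \ref{secstr}. Thus the $k$-th coefficient of a term $O_j$ is bounded by $CY^j\jp k^{-46}$, with $Y$ as in \eqref{Y}.

\subsection{The equation for the action}

We drop the index $k$ when there is no ambiguity. The derivative
$$\mathcal DT=T'-\tfrac12(\bg'\bg^{-1}T+T\bg^{-1}\bg')$$
satisfies $(|T|^2)'=2\re\jp{\mathcal DT,T}$. By \eqref{zero}, $\mathcal D=\partial_t-\mathcal S+O(Y^3)$. Let $y=p_k+i\omega h_k$, so that $z^+=\Pi y$. From \eqref{modes},
$$\Pi\mathcal Dy=i\omega z^++\Pi\left(\mathcal S(p_k-i\omega h_k)-2Hp_k+i\omega'h_k+\mathcal N_k\right)+O_3 .$$
Since $\Pi^2=\Pi$, we have $\Pi(\mathcal D\Pi)\Pi=0$. Since $y-\Pi y=O_2$, it follows that $\jp{(\mathcal D\Pi)y,z^+}=O_4$. With \eqref{tt} we obtain
$$(|z^+|^2)'=\left(\frac{\omega'}\omega-2H\right)|z^+|^2+2\re\left\langle\left(\mathcal S-H-\frac{\omega'}{2\omega}\right)z^-+\mathcal N_k,\,z^+\right\rangle+O_4 .$$
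The factor $a^2/\omega$ in the action removes the first term. Moreover $\omega'/\omega=-\frac12\omega^{-2}\bar P(k^\sharp,k^\sharp)+O(Y^3)$. Hence
\begin{equation}\label{dI}
I_k'=\frac{2a^2}{\omega_k}\re\jp{\mathcal L_kz_k^-+\mathcal N_k,\,z_k^+}+a^2O_4,
\end{equation}
where $\mathcal L_k$ is linear in $(H,\bar P)$ and smooth in $\bg$, uniformly in $k$. Substituting \eqref{tt} in \eqref{N}, we also have
\begin{equation}\label{Nk}
\mathcal N_k=\sum_{\substack{k_1+k_2=k\\k_1,k_2\neq0}}\ \sum_{\sigma_1,\sigma_2=\pm}\mathcal B^{\sigma_1\sigma_2}_{k_1k_2}\left(z^{\sigma_1}_{k_1},z^{\sigma_2}_{k_2}\right)+O_3 .
\end{equation}
The bilinear maps $\mathcal B$ depend smoothly on $\bg$. They and their derivatives in $\bg$ are bounded by $CN$, where $N=|k_1|+|k_2|$.

\subsection{Three-wave resonances}

The phase of a term of \eqref{Nk} in \eqref{dI} is $\Phi=\sigma_1\omega_{k_1}+\sigma_2\omega_{k_2}-\omega_k$.

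\begin{lm}\label{lmres}
Let $k_1$, $k_2$ and $k=k_1+k_2$ be non-zero. If $k_1$ and $k_2$ are collinear, then $\Pi_k\mathcal B^{\sigma_1\sigma_2}_{k_1k_2}(z^{\sigma_1}_{k_1},z^{\sigma_2}_{k_2})=0$. Otherwise $|\Phi|\geq C^{-1}N^{-3}$.
\end{lm}

\begin{proof}
In the collinear case, let $\rho$ be the rotation of angle $\frac\pi2$, for the metric $\bg$, around the common axis. It fixes the three frequencies. It acts as $-1$ on the trace-free symmetric tensors of the orthogonal plane, that is, on the common range of $\Pi_{k_1}$, $\Pi_{k_2}$ and $\Pi_k$. The expression \eqref{N} is covariant under linear isometries of $\bg$. So
$$-\Pi_k\mathcal B(z_1,z_2)=\rho\,\Pi_k\mathcal B(z_1,z_2)=\Pi_k\mathcal B(-z_1,-z_2)=\Pi_k\mathcal B(z_1,z_2),$$
and this tensor vanishes.

In the other case, Heron's formula for the triangle with sides $\omega_{k_1}$, $\omega_{k_2}$, $\omega_k$ gives
$$\prod_{\sigma_1,\sigma_2=\pm}|\sigma_1\omega_{k_1}+\sigma_2\omega_{k_2}-\omega_k|=4|k_1\wedge k_2|_{\bg}^2\geq C^{-1},$$
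because $k_1\wedge k_2$ is non-zero and has integer components. Each of the four factors is at most $CN$.
\end{proof}

\subsection{The normal form}

Let $\mathcal T$ be one of the terms $\omega_k^{-1}\jp{\mathcal B(z^{\sigma_1}_{k_1},z^{\sigma_2}_{k_2}),z_k^+}$ with $k_1$ and $k_2$ not collinear. We use \eqref{osc}, Lemma \ref{lmres}, and the bounds $H+|\bg'|\leq CY$ and $|\Phi'|\leq CNY$. They give
\begin{align*}
\left|\frac{a^2\mathcal T}{i\Phi}\right|&\leq Ca^2Y^3N^4\jp{k_1}^{-46}\jp{k_2}^{-46},\\
\left|a^2\mathcal T-\left(\frac{a^2\mathcal T}{i\Phi}\right)'\right|&\leq Ca^2Y^4N^8\jp{k_1}^{-46}\jp{k_2}^{-46}.
\end{align*}
These bounds remain summable in $(k_1,k_2)$ after multiplication by $\jp k^{21}\leq CN^{21}$. The term $\omega_k^{-1}\jp{\mathcal L_kz_k^-,z_k^+}$ is treated in the same way. Its phase is $-2\omega_k$, and $H'$ and $\bar P'$ are $O_2$. Integrating \eqref{dI}, we obtain
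$$\sum_k\jp k^{21}|I_k(t_2)-I_k(t_1)|\leq C\sup_{[t_1,t_2]}a^2Y^3+C\int_{t_1}^{t_2}a^2Y^4\,dt .$$
By \eqref{Y}, $a^2Y^3\leq C\ep^3a^{-5/8}$ and $a^2Y^4dt\leq C\ep^3a^{-1/2}\,d\log a$. This proves Proposition \ref{prpaction}.

\section{The background metric}\label{secback}

\subsection{The averaged equations}

We have $|z_k^+|^2+|z^+_{-k}|^2=2(|\Pi_kp_k|^2+\omega_k^2|\Pi_kh_k|^2)$. So \eqref{fried} can be written
\begin{equation}\label{F1}
24(aH)^2=a^2|\bar P|^2+\sum_kI_k|k|_{\bg}+a^2O_3 .
\end{equation}
By \eqref{eqH}, $12H'=-|\bar P|^2-\sum|p_k|^2+O_3$. With \eqref{fried} this gives
$$24(H'+H^2)=-|\bar P|^2-\sum_k\left(|p_k|^2-\omega_k^2|h_k|^2\right)+O_3 .$$
We multiply by $a$ and use \eqref{virial}, to find
\begin{equation}\label{F2}
(aH+aO_2)'=-\tfrac1{24}a|\bar P|^2+aO_3 .
\end{equation}
The mean value of \eqref{eqS} is, by \eqref{meanric},
$$\bar\Sigma'=-2H\bar\Sigma+\tfrac14\sum_k|h_k|^2(k^\sharp\otimes k)^\circ+O_3 .$$
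Using \eqref{virial} again, we obtain for $S=a\bar\Sigma=\frac12a\bg^{-1}\bar P+aO_2$ the equation
\begin{equation}\label{F3}
(S+aO_2)'=-HS+\frac1{8a}\sum_kI_k\frac{(k^\sharp\otimes k)^\circ}{|k|_{\bg}}+aO_3 .
\end{equation}
The errors are controlled by \eqref{Y}:
\begin{equation}\label{err}
aY^2\leq C\ep^2a^{-3/4},\qquad a^2Y^3\leq C\ep^3a^{-5/8},\qquad aY^3\leq C\ep^2a^{-5/8}H .
\end{equation}

\subsection{Proof of Proposition \ref{prpimprove}}

Integrating \eqref{F2}, we get
\begin{equation}\label{mono}
aH(t)+\frac1{24}\int_0^ta|\bar P|^2\,dt\leq\ep+C\ep^2\leq\tfrac32\ep .
\end{equation}
By \eqref{h1}, \eqref{h2} and \eqref{tt} at $t=0$, and by Proposition \ref{prpaction}, we have on $[0,T)$
\begin{equation}\label{act}
\sum_k\jp k^{21}I_k\leq C_0\ep^2,\qquad\sum_kI_k\frac{(k\cdot X)^2}{|k|}\geq C_0^{-1}\ep^2|X|^2 .
\end{equation}
By \eqref{F1} and \eqref{mono}, $\sum I_k|k|_{\bg}\leq60\ep^2$. Since $(k\cdot X)^2\leq|k||X|\,|k|_{\bg}|X|_{\bg}$, the second inequality in \eqref{act} gives
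$$C_0^{-1}\ep^2|X|^2\leq60\ep^2|X|\,|X|_{\bg}.$$
Thus $\bg\geq C_0^{-1}$. As $\det\bg\leq2$, we also have $\bg\leq C_0$.

Now \eqref{act} gives $\sum I_k|k|_{\bg}\geq C_0^{-1}\ep^2$, so that $aH\geq C_0^{-1}\ep$ by \eqref{F1}. Finally, by \eqref{tt}, \eqref{F1} and \eqref{act},
$$a^2Y_{10}^2\leq C_0\Big(a^2H^2+a^2|\bar P|^2+\sum_k\jp k^{21}I_k\Big)+Ca^2Y^4\leq C_0\ep^2 .$$
Hence $Y_{10}\leq C_0H$. The constants $C$ were all multiplied by an extra power of $\ep$, so the final constants depend only on $A_0$. \qed

\subsection{Proof of Proposition \ref{prplimit}}

We have $a\to\infty$. By Proposition \ref{prpaction} the actions converge, in the norm $\sum\jp k^{21}|\cdot|$, to limits $I^\infty_k$ with the stated bound. These satisfy \eqref{act}. By \eqref{F2} and \eqref{mono}, $a'=aH$ has a limit $c_\infty\geq\ep/A$, so $a/t\to c_\infty$.

We use the time $\theta=\log a$. By \eqref{mono} and \eqref{err}, the quantity $S+aO_2$ on the left of \eqref{F3} belongs to $L^2(d\theta)$. By \eqref{F3} its derivative in $\theta$ is bounded. It therefore tends to zero. This gives $t\bar P\to0$, and $d\bg/d\theta\to0$ by \eqref{zero}. We now integrate \eqref{F3} over $[\theta,\theta+1]$ and let $\theta\to\infty$. We find that every limit point $\gamma_\infty$ of $\bg$ has determinant one and satisfies
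\begin{equation}\label{crit}
\sum_kI_k^\infty\frac{(\gamma_\infty^{-1}k\otimes k)^\circ}{|k|_{\gamma_\infty}}=0 .
\end{equation}
This means that $\gamma_\infty$ is a critical point of $W(\gamma)=\sum I_k^\infty|k|_\gamma$ among metrics of determinant one.

Any two distinct such metrics can be diagonalized simultaneously. They are then joined by a path along which $|k|_\gamma^2=f_k(r)=\sum_jk_j^2e^{\alpha_jr}$, with $\sum\alpha_j=0$ and $\alpha\neq0$. Since $(f_k')^2\leq f_kf_k''$, we have
$$\frac{d^2}{dr^2}\sqrt{f_k}\geq\frac1{4\sqrt{f_k}}\sum_j\alpha_j^2k_j^2e^{\alpha_jr}.$$
By \eqref{act}, the frequencies with $I_k^\infty>0$ span $\R^3$. So $W$ is strictly convex along each of these paths. Its critical point is thus unique and is its minimum, and $\bg\to\gamma_\infty$. The limit of \eqref{F1} is $24c_\infty^2=W(\gamma_\infty)$. Together with \eqref{crit}, this is \eqref{equil}. \qed

\section{Geodesic completeness}\label{secgeo}

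We prove Proposition \ref{prpgeo}. Consider a future inextendible causal geodesic, with affine parameter $\tau$. The slices are compact, so $t\to\infty$ along it. We write its tangent vector as $E(\mathbf n+a^{-1}V)$, where $\mathbf n$ is the unit normal to the slices, $E>0$ and $|V|_\gamma\leq1$. The geodesic equation gives
\begin{gather*}
\frac{d\tau}{dt}=\frac{an}E,\qquad\frac{dx}{dt}=nV-\beta,\\
\frac{d\log E}{dt}=-nH|V|_\gamma^2-\frac n2P(V,V)-V\cdot\partial n .
\end{gather*}
The spatial momentum is $\xi=aE\gamma V$, and it satisfies
$$\left|\frac{d\xi}{dt}\right|\leq CaE\left(|\partial\gamma|+|\partial n|+|\partial\beta|\right)\leq CaEH .$$
It follows that $|dV/dt|\leq CH$.

We evaluate the function $\Theta_0$ of Section \ref{secosc} at $(t,x(t),V(t))$. Since $|V|_{\bg}\leq1+CH$, \eqref{th1} and \eqref{th3} give $|\Theta_0|\leq C_AH+CC_\nu H^2$. By \eqref{th2} and \eqref{th3},
$$\left|\frac{d\Theta_0}{dt}-p(V,V)\right|\leq C_A\nu H+CC_\nu H^2 .$$
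Therefore
$$\frac d{dt}\left(\log E+\tfrac12\Theta_0\right)\leq|\bar P|+C_A\nu H+CC_\nu H^2 .$$
We choose $\nu$ with $C_A\nu\leq\frac12$. By Proposition \ref{prplimit}, $|\bar P|\leq\frac12H$ for large $t$. Since $H^2$ is integrable and $\Theta_0$ is bounded, $E/a$ is bounded along the geodesic. So $d\tau/dt$ is bounded from below, and $\tau\to\infty$. \qed

\appendix

\section{The initial data: proof of Corollary \ref{cor}}\label{app}

\paragraph{Reduction to normalized data.} After a constant rescaling, we may assume that $\det g_0=1$. For small $\eta$, the developments contain metrics on $[-1,1]\times\T^3$ which depend smoothly on $\eta$ and equal $-dt^2+g_0$ at $\eta=0$. Consider the mean curvature of the graph $t=f(x)$, modulo constants, for functions $f$ of mean zero. Its linearization at $\eta=0$, $f=0$ is $\Delta_{g_0}$, which is invertible. The implicit function theorem gives a slice of constant mean curvature, which depends smoothly on $\eta$. We put it in harmonic coordinates and rescale it to have volume one.

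These operations add to $(\dot g,\dot K)$ a term of the form $(\mathcal L_Xg_0+cg_0,\nabla^2\dot f)$. They do not change $(\Pi_k\dot g_k,\Pi_k\dot K_k)$ for $k\neq0$. The new data satisfy $Y_m\leq C(m)|\eta|$ for every $m$ and for $\eta$ small. By the spanning assumption, the left-hand side of \eqref{h2} is at least $c\,\eta^2|X|^2$ for some $c>0$. By \eqref{fried}, $|H|$ is then comparable to $|\eta|$. We choose the time orientation for which $H>0$, and we set $\ep=H$.

Thus \eqref{h1} and \eqref{h2} hold with a constant $A_0$ independent of $\eta$. For the integer $s$ associated with $2A_0$, we have $Y_s\leq B\ep$ with $B$ independent of $\eta$. For small $\eta\neq0$, Theorem \ref{main} applies with the constants $2A_0$ and $2B$, and all its assumptions hold with strict inequalities. The past incompleteness follows from Hawking's theorem \cite{he}, since the slice is compact and its mean curvature is positive.

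\paragraph{Openness.} Fix such an $\eta$. By Cauchy stability, and because $\Delta-|K|^2$ is invertible, the development of any sufficiently close vacuum data contains a nearby slice of constant mean curvature. After normalization this slice still satisfies the assumptions of Theorem \ref{main}, with the constants $2A_0$ and $2B$.

\paragraph{An example.} Let $\delta$ be the Euclidean metric, and consider the transverse trace-free tensor
$$\psi=\cos x^1\left((dx^2)^2-(dx^3)^2\right)+\cos x^2\left((dx^3)^2-(dx^1)^2\right)+\cos x^3\left((dx^1)^2-(dx^2)^2\right).$$
The Laplacian is invertible on functions of mean zero. So the implicit function theorem gives a smooth family $g_\eta=\varphi_\eta^4(\delta+\eta\psi)$, with $\varphi_0=1$ and $\bar\varphi_\eta=1$, whose scalar curvature is a constant $R_\eta$. The linearized scalar curvature of $\psi$ vanishes, so $\varphi_\eta=1+O(\eta^2)$. The computation of \eqref{meanric} gives
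$$R_\eta=-\tfrac14\eta^2\,\overline{|\partial\psi|^2}+O(\eta^3)=-\tfrac34\eta^2+O(\eta^3).$$
Hence $H_\eta=\eta\sqrt{-R_\eta/(6\eta^2)}$ is smooth in $\eta$, and $(g_\eta,H_\eta g_\eta)$ solves the constraints. We have $\dot g=\psi$, whose frequencies span $\R^3$. This completes the proof of Corollary \ref{cor}. \qed

\end{document}
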